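# Pirogov–Sinai theory for the planar Potts model without a small parameter

Claude

*Autonomous unpublished manuscript*

### Abstract

We prove that, for every $q\ge5$, the first-order transition of the Potts model on $\mathbb Z^2$ survives all sufficiently small finite-range perturbations. The perturbation need not be symmetric, ferromagnetic, planar or reflection positive. More generally, wherever the planar Potts model has several pure phases, all of them coexist in the perturbed model after a small shift of the temperature and the fields. It follows that, for $q\ge5$, the Kertész line starts as a line of first-order transitions, and we determine its slope. We also prove that the nearest-neighbour Potts model on $\mathbb Z^d$, $d\ge3$, with weakly coupled layers has a discontinuous transition for every $q\ge5$. The main step is an exact contour representation, obtained by local rejection sampling.

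## 1 Introduction

The phase transition of the $q$-state Potts model on $\mathbb Z^2$ is continuous for $q\le4$ [12] and of first order for $q\ge5$ [10, 27]. The proofs of discontinuity pass through the six-vertex model. They stop working once a magnetic field or an interaction across the diagonals is added.

First-order transitions are nevertheless expected to be stable. Hansen and Klausen formulated this for the Kertész line, the percolation threshold of the random-cluster model in a field $h$. They conjectured that the pairs $(q,h)$ with a first-order transition form an open set [18, Conjecture 6.1], and they asked how the line meets the axis $h=0$. Their paper is part of the thesis [20].

Stability is known in the presence of a small parameter. For very large $q$ one can use reflection positivity [22] or Pirogov–Sinai theory [9, 23], also in a field [1, 6]. Other results assume high dimension [5] or a long interaction range [7, 24]. None of this covers $q=5$ in the plane, where the correlation length is about 2500 lattice spacings and the phases look nothing like ground states. In this paper, we remove the small parameter in two dimensions.

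### Organisation of the paper and main results

Let $\Lambda_r=[-r,r]^2\cap\mathbb Z^2$. A *perturbation of range $r$* is a real function $V$ of the spins in $\Lambda_r$. We write $\|V\|$ for its supremum norm and $V_x$ for its translate by $x$. Spin configurations $\sigma\in\{1,\dots,q\}^{\mathbb Z^2}$ have formal weight
$$\exp\Big(\beta\sum_{x\sim y}\mathbf 1_{\sigma_x=\sigma_y}+\sum_xV_x(\sigma)\Big).$$
Let $P(\beta,V)$ be the pressure and $\mathcal G(\beta,V)$ the set of translation-invariant Gibbs measures. The unperturbed transition is at $\beta_c=\log(1+\sqrt q)$ [2]. We call $\beta_0$ a *coexistence point*, with set of *labels* $\mathcal M$, in the following two cases.

* **(I)** $q\ge5$, $\beta_0=\beta_c$ and $\mathcal M=\{0,1,\dots,q\}$.
* **(II)** $q\ge2$, $\beta_0>\beta_c$ and $\mathcal M=\{1,\dots,q\}$.

At $\beta_0$, let $\mu^0$ be the free state and, for $m\ge1$, let $\mu^m$ be the state with boundary colour $m$. Fix integers $r,k\ge1$. Two measures are *$\eta$-close* if their spin marginals on $\Lambda_k$ are within $\eta$ in total variation. Set
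$$\mathcal E=\mathbf 1_{\sigma_0=\sigma_{e_1}}+\mathbf 1_{\sigma_0=\sigma_{e_2}},\qquad a=\mu^1[\sigma_0=1]>\tfrac1q.$$
In case (I), the energy jump $\Delta=\mu^1[\mathcal E]-\mu^0[\mathcal E]$ is positive [10].

**Theorem 1.1.** *Let $q\ge5$ and $\eta>0$. There is $\varepsilon>0$ with the following property. For every $V$ of range $r$ with $\|V\|\le\varepsilon$, there is $\beta$ with $|\beta-\beta_c|\le\eta$ such that $\mathcal G(\beta,V)$ contains a measure $\eta$-close to $\mu^0$ and a measure $\eta$-close to one of $\mu^1,\dots,\mu^q$. In particular, the derivative of $P(\cdot,V)$ jumps by at least $\Delta-4\eta$ at $\beta$.*

If the fields may be adjusted too, all phases survive, as the Gibbs phase rule predicts.

**Theorem 1.2.** *Let $\beta_0$ be a coexistence point and $\eta>0$. There is $\varepsilon>0$ with the following property. For every $V$ of range $r$ with $\|V\|\le\varepsilon$, there are $\beta,h_1,\dots,h_q$ with $|\beta-\beta_0|,|h_j|\le\eta$ such that $\mathcal G(\beta,V+\sum_jh_j\mathbf 1_{\sigma_0=j})$ contains a measure $\eta$-close to $\mu^m$ for every $m\in\mathcal M$. In case (II) one may take $\beta=\beta_0$.*

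For $V=h\mathbf 1_{\sigma_0=1}$ with $h>0$, let $\phi^0_{\beta,h}$ and $\phi^1_{\beta,h}$ be the free and wired random-cluster measures with a ghost vertex. The Kertész line $\beta_K(h)$ is the threshold for an infinite cluster of lattice edges under $\phi^1_{\beta,h}$.

**Theorem 1.3.** *Let $q\ge5$. For all small $h>0$, the pressure is not differentiable in $\beta$ at $\beta_K(h)$. At this point the wired measure percolates and the free measure does not. Moreover,*
$$\beta_K(h)=\beta_c-\frac{a-1/q}{\Delta}\,h+o(h).$$

This proves the conjectured openness, in the variable $h$, at every zero-field discontinuity of the planar Potts model.

Our last result concerns $d\ge3$, where the transition is expected to be discontinuous for all $q\ge3$. We know of no earlier proof for a three-dimensional nearest-neighbour Potts model with $q=5$.

**Theorem 1.4.** *Let $q\ge5$ and $d\ge3$. Consider the Potts model on $\mathbb Z^d$ with coupling $1$ in two lattice directions and $J$ in the others. If $J>0$ is small enough, then at the critical temperature the spontaneous magnetisation is positive and the pressure is not differentiable in $\beta$.*

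Section 2 collects known facts. In Section 3, we show that free and monochromatic partition functions depend quasi-locally on the domain, whatever its shape. In Section 4, we bound the probability that many blocks belong to no phase. In Section 5, we accept each block into a phase with a probability that cancels the error of the local approximation. Accepted regions can then be summed out exactly, which leaves a classical contour model. Sections 6 and 7 prove the theorems.

The acceptance step adapts the rejection sampler of Jerrum, Valiant and Vazirani [19], in the local form given by Feng and Yin [14]. Summing out blocks class by class goes back to Olivieri and Picco [25], and Ott [26] derives cluster expansions from mixing. These works concern a single phase. Section 4 combines chessboard estimates, as in [22], with strips of alternating crossings like those in [13].

## 2 Preliminaries

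Fix a coexistence point $\beta_0$ and put $v=e^{\beta_0}-1$. Distances are in the supremum norm. The constants $c,C>0$ depend only on $q$ and $\beta_0$, and in Section 7 on $d$.

### 2.1 Potts and random-cluster measures

For finite $D\subset\mathbb Z^2$, let $E_0(D)$ be the set of edges with both endpoints in $D$. For $m\ge1$, let $E_m(D)$ be the set of edges with at least one endpoint in $D$.

A *configuration in $D$ with label $m$* is a pair $\zeta=(\sigma,\omega)$ of spins on $D$ and open or closed bonds on $E_m(D)$, such that open bonds join equal spins. If $m\ge1$, the spins outside $D$ are set to $m$. The weight is $w(\zeta)=v^{|\omega|}$, where $|\omega|$ counts open bonds.

Let $Z_m(D)$ be the total weight, with $Z_m(\emptyset)=1$, and let $\mu^m_D$ be the normalised measure. Its infinite-volume limit is again denoted $\mu^m$, and it is ergodic. The bond marginal of $\mu_D^m$ is the free random-cluster measure $\phi^0_D$ if $m=0$ and the wired measure $\phi^1_D$ otherwise. We use the following facts.

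**(F1)** The measure $\phi^0_D$ increases with $D$, the measure $\phi^1_D$ decreases with $D$, and both increase with $\beta$. For $m\geq1$,
$$\mu^m_D[\sigma_x=m]=\tfrac1q+\tfrac{q-1}q\phi^1_D[x\leftrightarrow D^c].$$
The limits $\phi^0_\beta$ and $\phi^1_\beta$ are mixing, and respectively left- and right-continuous in $\beta$. They coincide exactly when the pressure is differentiable at $\beta$, hence outside a countable set. They also coincide whenever $\phi^1_\beta$ does not percolate. The statements about the limits hold in every dimension, for anisotropic couplings, and with a ghost vertex [4, 17, 18].

**(F2)** On $\mathbb Z^2$, for $\beta<\beta_c$, the probability $\phi^1_{\Lambda_n}[0\leftrightarrow\Lambda_n^c]$ decays exponentially. Planar duality exchanges free and wired measures and fixes $\beta_c$. The two measures agree for $\beta\neq\beta_c$ [2, 11].

**(F3)** For $q\ge5$, we have $\phi^0_{\beta_c}[0\leftrightarrow\Lambda_n^c]\le Ce^{-cn}$ [10, 12].

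**(F4)** *Chessboard estimate* [3, 16]. Tile a torus by $n$ translates of a box, with an even number in each direction and with adjacent boxes sharing their boundary sites. For an event $E$ in one box, let $E^\sharp$ be the intersection of its $n$ images under repeated reflection. If $E_1,\dots,E_j$ are bond events in distinct boxes, the torus measure satisfies
$$\phi_{\mathbb T}\Big[\bigcap_iE_i\Big]\le\prod_i\phi_{\mathbb T}[E_i^\sharp]^{1/n}.$$
This applies because the joint law of spins and bonds is reflection positive through sites.

### 2.2 Explorations

An *$m$-piece* is an open cluster if $m=0$, and a connected component of $\{x:\sigma_x\ne m\}$ if $m\ge1$. The *hull* $H^m(S)$ consists of $S$, the $m$-pieces meeting $S$ and, if $m\ge1$, all neighbours of these pieces. By construction,
$$\text{an edge from }x\in H^m(S)\text{ to }y\notin H^m(S)\text{ is closed if }m=0,\text{ and has }\sigma_x=m\text{ if }m\ge1.\tag{2.1}$$

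To *explore $S$ in $D$* is to reveal the set $H=H^m(S\cap D)\cap D$, its spins, and the bonds in $E_m(D)\setminus E_m(D\setminus H)$. For an outcome $X$, write $H_X$ for the revealed set and $w(X)$ for the weight of the revealed bonds.

By (2.1), the configurations with outcome $X$ are exactly the completions of $X$ by an arbitrary configuration in $D\setminus H_X$ with label $m$. Thus the conditional law of the rest is $\mu^m_{D\setminus H_X}$, and
$$\mu^m_D[X]=w(X)\frac{Z_m(D\setminus H_X)}{Z_m(D)}.\tag{2.2}$$

**Lemma 2.1.** *For all $m\in\mathcal M$, finite $D$ and $x\in D$, the $\mu^m_D$-probability that $x$ lies in an $m$-piece of diameter at least $n$ is at most $Ce^{-cn}$.*

*Proof.* For $m=0$, use (F1) and (F3). For $m\ge1$, all edges leaving the piece are closed, so a dual circuit of diameter at least $n$ surrounds $x$. By (F1), this is at most as likely as under $\phi^1_{\beta_0}$. There, dual connections decay exponentially by (F2) or (F3). $\square$

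## 3 Quasi-locality of partition functions

**Lemma 3.1.** *For $m\in\mathcal M$ there are translation-covariant numbers $\psi_m(x,D)$, defined for all $x\in D\subset\mathbb Z^2$, such that:*

1. *$\log Z_m(D)=\sum_{x\in D}\psi_m(x,D)$ for finite $D$;*
2. *$|\psi_m(x,D)-\psi_m(x,D')|\le Ce^{-cR}$ if $D$ and $D'$ agree on $x+\Lambda_R$;*
3. *$\psi_m(x,\mathbb Z^2)=f:=P(\beta_0,0)$ for every $m$.*

*Proof.* Let $\pi_0(x,D)=\mu^0_D[x\text{ is isolated}]$ and, for $m\geq 1$, let $\pi_m(x,D)=\mu^m_D[\sigma_x=m]$. These probabilities are at least $c$, and they decrease with $D$ by (F1).

Put $D_R=D\cap(x+\Lambda_R)$ and explore $D\setminus D_R$. If $x\notin H_X$, the conditional probability of the event in question is $\pi_m(x,D\setminus H_X)\ge\pi_m(x,D_R)$. By Lemma 2.1,
$$0\le\pi_m(x,D_R)-\pi_m(x,D)\le\mu^m_D[x\in H_X]\le Ce^{-cR}.\tag{3.1}$$

The ratio $Z_m(D)/Z_m(D\setminus\{x\})$ equals $q/\pi_0(x,D)$ for $m=0$. For $m\ge1$ it equals $e^{\beta_0j}/\pi_m(x,D)$, where $j$ counts the neighbours of $x$ outside $D$. Define $\psi_m(x,D)$ as the logarithm of this ratio for the set $\{y\in D:y\le x\}$, in lexicographic order.

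Claim 1 is a telescoping sum. Estimate (3.1) gives claim 2 and extends $\psi_m$ to infinite sets. Finally, $\log Z_m(\Lambda_n)=|\Lambda_n|\psi_m(0,\mathbb Z^2)+O(n)$, and the pressure does not depend on the boundary condition. This gives claim 3. $\square$

We use three scales: a large integer $s$, and $\ell=3s$ and $L=\ell^2$. Define
$$\tilde\psi_m(x,D)=\psi_m\big(x,D\cup(x+\Lambda_\ell)^c\big),\qquad\tilde Z_m(D)=\exp\sum_{x\in D}\tilde\psi_m(x,D).$$
Then $\tilde\psi_m(x,D)=f$ whenever $x+\Lambda_\ell\subset D$, and
$$|\tilde\psi_m(x,D)-\psi_m(x,D)|\le Ce^{-c\max(\ell,\operatorname{dist}(x,D^c))}.\tag{3.2}$$

The *blocks* are $B_i=Li+\{0,\dots,L-1\}^2$ for $i\in\mathbb Z^2$. Distances between blocks refer to their indices, so each block has eight neighbours. The *core* of $B_i$ consists of its sites at distance more than $10\ell$ from $B_i^c$. A set $D$ *fits* $B_i$ if it contains all sites of $B_i$ at distance more than $2\ell$ from $B_i^c$.

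We may assume $\eta$ so small that no two of the $\mu^m$ are $\eta$-close. A block is

* *$m$-small* if all $m$-pieces meeting it have diameter at most $\ell$;
* *$m$-typical* if the empirical distribution of the spins over all translates of $\Lambda_k$ in its core is $\eta/3$-close to $\mu^m$;
* *$m$-good* if it is both.

A block is good for at most one label. For finite $D$ fitting $B_i$, the outcome of exploring $B_i$ in $D$ determines whether $B_i$ is $m$-good. Summing over the good outcomes, set
$$\gamma^m_i(D)=\sum_{X\text{ good}}w(X)\frac{\tilde Z_m(D\setminus H_X)}{\tilde Z_m(D)}.\tag{3.3}$$

**Lemma 3.2.** *As $s\to\infty$, both $\mu^m_D[B_i\text{ is }m\text{-good}]$ and $\gamma^m_i(D)$ tend to $1$, uniformly over $m\in\mathcal M$ and finite $D$ fitting $B_i$. Moreover, $\gamma^m_i(D)$ depends only on the part of $D$ within distance $4\ell$ of $B_i$, so it is also defined for infinite $D$.*

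*Proof.* For $S\subset D$,
$$\log\frac{Z_m(D\setminus S)}{Z_m(D)}=-\sum_{x\in S}\psi_m(x,D)+\sum_{x\in D\setminus S}\big(\psi_m(x,D\setminus S)-\psi_m(x,D)\big).$$
The terms with $\operatorname{dist}(x,S)>\ell$ contribute $O(|S|e^{-c\ell})$, and they vanish when $\psi_m$ is replaced by $\tilde\psi_m$. Applying (3.2) to the other terms gives
$$\frac{Z_m(D\setminus S)}{Z_m(D)}=\frac{\tilde Z_m(D\setminus S)}{\tilde Z_m(D)}\exp\big(O(|S|e^{-c\ell})\big).\tag{3.4}$$
The ratio on the right depends on $D$ only within distance $2\ell$ of $S$. A good outcome has $H_X$ within distance $\ell+1$ of $B_i$, which proves the locality of $\gamma_i^m$. By (2.2) and (3.4),
$$\gamma^m_i(D)=(1+o(1))\,\mu^m_D[B_i\text{ is }m\text{-good}].$$

The block is $m$-small with probability $1-o(1)$, by Lemma 2.1. Now explore only its core. If all revealed pieces have diameter at most $\ell$, then the $2\ell$-neighbourhood of $H_X$ lies in $D$. By (2.2) and (3.4), the probability of such an outcome is independent of $D$ up to a factor $1+o(1)$. Hence the law of the core is within $o(1)$ of its law under $\mu^m$. By the ergodic theorem, the block is $m$-typical with probability $1-o(1)$. $\square$

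## 4 Blocks that belong to no phase

Arbitrary boundary conditions can force an interface through a block. The estimates of this section therefore concern the pure phases themselves.

A *square* is a translate of $[0,s]^2$ by an element of $s\mathbb Z^2$. A *tile* is a union of three consecutive squares in a row or a column. The tiles fall into six tilings of the plane.

A tile is *primal* if an open path inside it joins its two short sides. It is *mixed* if it is not primal but has a *short crossing*, meaning an open path inside it joining its two long sides. Note that
$$\text{a tile that is perpendicular to a primal tile and shares a square with it is primal or mixed.}\tag{4.1}$$

By duality, a mixed tile is crossed the short way by both an open path and a dual path. Fixing their four endpoints writes the event of being mixed as a union of at most $(3s+1)^4$ *elementary* events.

**Lemma 4.1.** *Let $q\ge5$. Consider the planar torus of side $6sN$, tiled by $12N^2$ parallel tiles. For every $\beta>0$ and every elementary event $E$,*
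$$\limsup_{N\to\infty}\phi_{\mathbb T,\beta}[E^\sharp]^{1/(12N^2)}\le e^{-cs}.$$

*Proof.* Suppose the tiles are horizontal. On $E^\sharp$, the reflected paths join up. Each of the $2N$ columns of tiles then contains an open cycle and a dual cycle, both winding vertically. Their left-to-right order alternates between columns.

Pair the columns so that the open cycles lie between the dual ones. We obtain $N$ disjoint deterministic strips of width at most $6s$, each containing an entire winding open cluster. The other pairing gives the same statement for the dual configuration.

Let $\beta\le\beta_c$, fix a strip, and condition on the clusters of all vertices outside it. This determines the events in the other strips and leaves a free measure on a subgraph of the strip.

Delete the at most $6s$ edges between two consecutive rows. This changes the law of the remaining bonds by a factor of at most $q^{6s}$, and it leaves a subgraph of $\mathbb Z^2$. A winding cluster leaves an open path from the bottom row to the top row. By (F1) and (F3), the conditional probability of the event in the strip is at most $C^se^{-6csN}$. Therefore
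$$\phi_{\mathbb T,\beta}[E^\sharp]\le\big(C^se^{-6csN}\big)^N.$$

For $\beta>\beta_c$, apply the same argument to the dual configuration. Its law has density at most $q^2$ with respect to the torus measure at the dual parameter [2]. $\square$

Call a block *calm* if there is $m\in\mathcal M$ such that it and its eight neighbours are $m$-good.

**Proposition 4.2.** *For every $\delta>0$ and all large $s$, the following holds for all $m_0\in\mathcal M$ and all finite sets $\mathcal S$ of blocks:*
$$\mu^{m_0}[\text{no block in }\mathcal S\text{ is calm}]\le\delta^{|\mathcal S|}.$$

*Proof.* If block $i$ is not calm, one of two events occurs.

* (a) There is no $m\in\mathcal M$ for which the nine blocks around $i$ are all $m$-small.
* (b) For some $m\in\mathcal M$, one of these blocks is $m$-small but not $m$-typical.

At least half of $\mathcal S$ has the same type, and a fraction $1/36$ of that half has mutual distances at least $6$. A union bound over subsets costs $2^{|\mathcal S|+1}$. It therefore suffices to show that, for $n$ blocks at mutual distance at least $6$, either event occurs at all of them with probability $o(1)^n$ as $s\to\infty$.

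*Event (a).* Consider the tiles within the 25 blocks around $i$. If all are primal, their long crossings form a connected set of a single colour $m$. This set surrounds each square meeting the nine central blocks, inside the concentric box of side $3s$. So these blocks are $m$-small. If instead no tile has a short crossing, no open path leads from such a square to the boundary of that box, and the blocks are $0$-small.

In case (I), it follows from (4.1) that event (a) forces a mixed tile. By (F4) and Lemma 4.1, any $j$ tiles of one tiling are all mixed with probability at most
$$\big((3s+1)^4e^{-cs}\big)^j$$
under every limit of torus measures. For $\beta\ne\beta_c$ that limit is the unique random-cluster measure. Letting $\beta\uparrow\beta_c$ or $\beta\downarrow\beta_c$ gives the same bound under $\phi^0_{\beta_c}$ and $\phi^1_{\beta_c}$.

There are at most $(CL^2)^n$ choices of one mixed tile near each block, and at least $n/6$ of the chosen tiles belong to one tiling. This gives the claim.

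In case (II), event (a) forces a tile that is not primal, and hence a dual path of diameter at least $s$. By (F2) and duality, this has conditional probability at most $CL^2e^{-cs}$, given all bonds farther than $s$ from the 25 blocks. The claim follows by successive conditioning.

*Event (b).* Fix a block $B_j$, and condition on the spins outside it and the bonds not touching it. For a given $m$, reveal in addition the hull $H^m(B_j^c)$. The remaining set $D$ carries the measure $\mu^m_D$. If $B_j$ is $m$-small, then $D$ fits $B_j$.

By Lemma 3.2, the conditional probability that $B_j$ is $m$-small but not $m$-typical for some $m$ is $o(1)$. This event depends only on the configuration within distance $2\ell$ of $B_j$, so successive conditioning applies again. $\square$

## 5 The contour representation

Fix $\delta\in(0,1/4)$. Take $s\geq r$ so large that Proposition 4.2 holds and $|\gamma^m_i(D)-1|\le\delta$ in Lemma 3.2. Choose $\varepsilon_0>0$ with $e^{2\varepsilon_0L^2}\le1+\delta$, and let $\|V\|\le\varepsilon_0$.

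### 5.1 Accepting and rejecting blocks

Order the four classes of $\mathbb Z^2/2\mathbb Z^2$. Write $j\prec i$ if $j$ is a neighbour of $i$ in an earlier class. Any two neighbours are comparable. Define
$$D^m_i=\mathbb Z^2\setminus\bigcup_{j\prec i}H^m(B_j),\qquad\alpha^m_i=\frac{1-\delta}{\gamma^m_i(D^m_i)}\,\mathbf 1\big[B_i\text{ and all }B_j,\ j\prec i,\text{ are }m\text{-good}\big].$$
On the event in the indicator, $D_i^m$ fits $B_i$ and $\alpha^m_i\in[1-2\delta,1]$. We also set
$$\alpha^*_i=\exp\Big(\varepsilon_0L^2+\sum_{x\in B_i}V_x\Big)-\sum_{m\in\mathcal M}\alpha^m_i.\tag{5.1}$$
At most one term of the last sum is non-zero. Hence
$$0\le\alpha^*_i\le2,\qquad\text{and}\qquad\alpha^*_i\le3\delta\ \text{ if block }i\text{ is calm}.\tag{5.2}$$
All these functions depend only on the configuration within distance $2\ell$ of the nine blocks around $i$.

### 5.2 Contours

A *marking* gives each block a mark $\chi_i\in\mathcal M\cup\{*\}$, equal to one fixed label for all but finitely many blocks. A block is *correct* if it and its neighbours carry the same mark, and this mark is in $\mathcal M$.

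Group the blocks into $2\times2$ *cells*. Two cells are adjacent if they share a side or a corner. Consider the cells containing a block within distance $6$ of an incorrect block. A *contour* $Y$ is a connected component $\bar Y$ of this set of cells, together with the marks on it. We write $|\bar Y|$ for its number of cells.

As usual, each component of the complement of $\bar Y$ has a constant label along its boundary, and markings correspond to families of non-adjacent contours with matching labels [15, Chapter 7]. For a finite set $A$ of cells with connected complement, let $\Omega_m(A)$ be the set of markings that equal $m$ outside $A$ and whose contours neither meet nor are adjacent to $A^c$.

Let $A$ be a large square array of cells, let $D_A$ be its set of sites, and let $m_0\in\mathcal M$. For configurations $\zeta$ in $D_A$ with label $m_0$ and markings $\chi\in\Omega_{m_0}(A)$, define
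$$\mathbf P^{m_0}_A[\zeta,\chi]\propto w(\zeta)\prod_{B_i\subset D_A}\alpha_i^{\chi_i}(\zeta).$$
At the boundary, blocks outside $D_A$ are ignored in the definition of $\alpha_i^{m_0}$, and $D^{m_0}_i$ is intersected with $D_A$.

Marks at distance at least $10$ blocks from the outside are unconstrained. Summing over them with (5.1) shows that, away from the boundary, the spin marginal satisfies the DLR equations for $(\beta_0,V)$.

**Proposition 5.1.** *There are weights $\rho(Y)$, invariant under translations of the cell lattice and independent of $A$ and $m_0$, such that*
$$\mathbf P^{m_0}_A[\chi]\propto\prod_{Y\text{ contour of }\chi}\rho(Y).$$
*For large $s$, they satisfy $0\le\rho(Y)\le(C\delta^{1/100})^{|\bar Y|}$.*

*Proof.* Fix the marking $\chi$.

*Step 1: the blocks that are kept.* Let $\mathcal K$ be the smallest set of blocks that contains all blocks within distance $2$ of an incorrect one, and that contains $j$ whenever $j\prec i\in\mathcal K$. There are four classes, so $\mathcal K$ stays within distance $5$ of the incorrect blocks. If $j\notin\mathcal K$, then all blocks within distance $3$ of $j$ have the mark $\chi_j\in\mathcal M$.

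Consider a configuration with $\prod_{i\in\mathcal K}\alpha_i^{\chi_i}\ne0$, and set
$$U=\bigcup_{i\in\mathcal K}B_i\ \cup\bigcup_{i\in\mathcal K,\ \chi_i\ne*}H^{\chi_i}(B_i).$$
Each of these hulls stays within distance $\ell+1$ of its block. Let $D_m$ be the set of sites of $D_A\setminus U$ in blocks marked $m$. For different labels these sets are far apart. Let $\mathsf X$ record the set $U$, its spins, and the bonds outside $\bigcup_mE_m(D_m)$.

A site of $U$ adjacent to $D_m$ lies in the hull of a block marked $m$. By (2.1), the configurations with record $\mathsf X$ are therefore exactly its completions by an arbitrary configuration with label $m$ in each $D_m$.

The record determines $\alpha_i^{\chi_i}$ for every $i\in\mathcal K$. If $i$ is incorrect, this holds because all blocks within distance $2$ are kept. If $i$ is correct, it holds because every $j\prec i$ is kept and has the same mark as $i$.

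*Step 2: summing out the other blocks.* Let $\mathcal J_m$ be the set of blocks in $A$, outside $\mathcal K$, that are marked $m$. We claim that, given $\mathsf X$,
$$\sum_{\zeta\text{ in }D_m}w(\zeta)\prod_{j\in\mathcal J_m}\alpha^m_j=(1-\delta)^{|\mathcal J_m|}\,\tilde Z_m(D_m).\tag{5.3}$$

Explore the blocks of $\mathcal J_m$ one at a time, in increasing order of class. Only good outcomes contribute. Suppose it is the turn of $j$, and let $D$ be the unexplored part of $D_m$.

Every kept neighbour $i$ of $j$ satisfies $i\prec j$, since otherwise $j$ would be kept. So the neighbours whose hulls have been revealed are exactly those with $i\prec j$, and they are all $m$-good. Consequently, $D$ agrees with $D^m_j\cap D_A$ within distance $4\ell$ of $B_j$.

The pieces meeting $B_j\setminus D$ have already been revealed and have diameter at most $\ell$. Hence, if $X$ is the outcome of exploring $B_j$ in $D$,
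$$\alpha^m_j=\frac{1-\delta}{\gamma^m_j(D)}\mathbf 1[X\text{ is good}].$$
By the definition (3.3),
$$\sum_Xw(X)\,\alpha^m_j\,\tilde Z_m(D\setminus H_X)=(1-\delta)\tilde Z_m(D).$$
After the last block nothing is unexplored, and $\tilde Z_m(\emptyset)=1$. Applying this identity from the last block back to the first proves (5.3).

*Step 3: factorisation.* We have
$$\log\tilde Z_m(D_m)=f|D_m|+\sum_{x\in D_m}\big(\tilde\psi_m(x,D_m)-f\big).$$
A term of the sum vanishes unless $x$ is within distance $\ell$ of $U$ or of $D_A^c$. The terms near $D_A^c$ do not depend on $\chi$ or $\mathsf X$.

Let $m(x)$ be the mark of the block containing $x$. Up to a positive factor independent of $\chi$, the total weight of $\chi$ is thus
$$\sum_{\mathsf X}w(\mathsf X)\,e^{-f|U|}\exp\Big(\sum_{x\notin U}\big(\tilde\psi_{m(x)}(x,U^c)-f\big)\Big)\prod_{i\in\mathcal K}\frac{\alpha_i^{\chi_i}}{1-\delta}.\tag{5.4}$$
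Here we used that $f$ is the same for all labels.

Everything in (5.4) takes place within distance $4\ell$ of the kept blocks, and hence inside the supports of the contours. The parts of $\mathsf X$ in different supports can be chosen independently. So (5.4) equals $\prod_Y\rho(Y)$, where $\rho(Y)$ is the value of (5.4) for the marking whose only contour is $Y$.

*Step 4: the bound.* Take the marking whose only contour is $Y$, and let $m_0$ now denote its exterior label. By Step 1,
$$\mu^{m_0}_{D_A}[\mathsf X]=w(\mathsf X)\frac{\prod_mZ_m(D_m)}{Z_{m_0}(D_A)}.$$
Let $A$ increase to the whole plane. Lemma 3.1 and dominated convergence give
$$\mu^{m_0}[\mathsf X]=w(\mathsf X)\,e^{-f|U|}\exp\sum_{x\notin U}\big(\psi_{m(x)}(x,D_{m(x)})-f\big).$$

By (3.2), replacing $\psi$ by $\tilde\psi$ changes the exponent by at most $C|U|e^{-c\ell}$. Since $|U|\le4L^2|\bar Y|$, this is at most $|\bar Y|$ for large $s$. Distinct records are disjoint events, so
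$$\rho(Y)\le C^{|\bar Y|}\,\mu^{m_0}\Big[\prod_{i\in\mathcal K}\alpha_i^{\chi_i}\Big].$$

Call $i$ a *seed* if $\chi_i=*$, or if $i$ and one of its neighbours carry different marks in $\mathcal M$. Every incorrect block is within distance $1$ of a seed, so there are at least $|\bar Y|/100$ seeds.

A calm seed of the first kind contributes a factor at most $3\delta$, by (5.2). A calm seed of the second kind makes the product vanish, because a block is good for at most one label. Therefore
$$\prod_{i\in\mathcal K}\alpha_i^{\chi_i}\le2^{|\mathcal K|}\prod_{i\text{ seed}}\big(3\delta+\mathbf 1[i\text{ is not calm}]\big).$$
Expand the last product and apply Proposition 4.2. Its expectation is at most $(4\delta)^{|\bar Y|/100}$. $\square$

### 5.3 A stable phase

Let $\Xi_m(A)=\sum_{\chi\in\Omega_m(A)}\prod_Y\rho(Y)$. We use the following consequence of the main theorem of Pirogov–Sinai theory. It says that a label of minimal truncated free energy is stable.

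**Theorem 5.2** (Zahradník [28]; Borgs and Imbrie [8]). *There are $\tau_0$ and $C_0$, depending only on $q$, with the following property. If the contour weights are translation invariant and $0\le\rho(Y)\le e^{-\tau_0|\bar Y|}$, then some label $m$ satisfies*
$$\Xi_j(A)\le e^{C_0|\partial A|}\,\Xi_m(A)$$
*for all $j\in\mathcal M$ and all finite $A$ with connected complement.*

By compactness, every translation-invariant Gibbs measure of a small perturbation is close to an unperturbed one, which could be a mixture of phases. The next proposition says that one of them is close to a pure phase.

**Proposition 5.3.** *For every $\eta>0$ there is $\varepsilon_0>0$ with the following property. For every $V$ of range $r$ with $\|V\|\le\varepsilon_0$, the set $\mathcal G(\beta_0,V)$ contains a measure $\eta$-close to $\mu^m$ for some $m\in\mathcal M$.*

*Proof.* For small $\delta$, Theorem 5.2 applies to the weights of Proposition 5.1. Let $m$ be the label it provides.

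Erase an exterior contour $Y$, and refill each interior component $I$, of label $m(I)$, with a marking from $\Omega_m(I)$. This gives
$$\mathbf P^m_A[Y\text{ is an exterior contour}]\le\rho(Y)\prod_I\frac{\Xi_{m(I)}(I)}{\Xi_m(I)}\le\big(C\delta^{1/100}\big)^{|\bar Y|}.$$
At most $C^n$ contours with $n$ cells cover or surround a given cell. For small $\delta$, each block therefore has mark $m$, and so is $m$-typical, with probability at least $1-\eta/3$.

For large $s$, the translates of $\Lambda_k$ that lie in a core have density at least $1-\eta/3$. Average the spin marginal of $\mathbf P_A^m$ over the translations by $-x$, $x\in D_A$, and take a subsequential limit as $A$ grows. The limit lies in $\mathcal G(\beta_0,V)$ and is $\eta$-close to $\mu^m$. $\square$

## 6 Proofs of Theorems 1.1, 1.2 and 1.3

Note that $\mathcal G(\beta_0+u,V)=\mathcal G(\beta_0,V+u\mathcal E)$. Translation-invariant Gibbs measures are tangent to the convex pressure, so
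$$\nu[W]\ge P(\beta_0,W)-P(\beta_0,0)\ge\mu^j[W]\qquad\text{for }\nu\in\mathcal G(\beta_0,W),\ j\in\mathcal M.\tag{6.1}$$

Let $S_m$ be the set of $W$ of range $r$ for which $\mathcal G(\beta_0,W)$ contains a measure $\eta$-close to $\mu^m$. Limits of Gibbs measures are Gibbs measures, so $S_m$ is closed. By Proposition 5.3, the sets $S_m$ cover $\{\|W\|\le\varepsilon_0\}$. It suffices to prove the theorems for small $\eta$.

*Proof of Theorem 1.1.* Assume $\eta\le\Delta/8$. Put $t=\min(\eta,\varepsilon_0/4)$ and $\varepsilon=\min(\varepsilon_0/2,t\Delta/4)$. The segment
$$W_u=V+u\mathcal E,\qquad|u|\le t,$$
is covered by the two closed sets $S_0$ and $S_1\cup\dots\cup S_q$.

If $\nu$ is $\eta$-close to $\mu^0$, then
$$\nu[W_t]-\mu^1[W_t]\le2\varepsilon-\tfrac34t\Delta<0.$$
By (6.1), $W_t\notin S_0$. Comparing with $\mu^0$ in the same way shows that $W_{-t}\notin S_1\cup\dots\cup S_q$. Since the segment is connected, some $W_u$ lies in both sets. Take $\beta=\beta_c+u$. The expectations of $\mathcal E$ in the two resulting measures are subgradients of $P(\cdot,V)$ at $\beta$, and they differ by at least $\Delta-4\eta$. $\square$

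*Proof of Theorem 1.2.* Let $b=\mu^2[\sigma_0=1]<a$. Put $g_0=(\mu^1[\mathcal E]-\mathcal E)/\Delta$ in case (I) and $g_0=0$ in case (II). For $m\ge1$, put
$$g_m=\frac{\mathbf 1_{\sigma_0=m}-b-(1/q-b)g_0}{a-b}.$$
Then $\mu^j[g_m]=\mathbf 1_{j=m}$ for $j,m\in\mathcal M$. Take $\eta$ so small that the expectations of each $g_j$ in two $\eta$-close measures differ by at most $1/(4|\mathcal M|)$.

For a probability vector $\lambda$ on $\mathcal M$, let
$$W_\lambda=V+t\sum_{m\in\mathcal M}\lambda_mg_m.$$
Choose $t$ so that the added term has norm at most $\varepsilon_0/2$ and shifts $\beta$ and the fields by at most $\eta$. Let $\varepsilon=\min(\varepsilon_0/2,t/(8|\mathcal M|))$.

If $W_\lambda\in S_m$, then (6.1) gives
$$t\lambda_m+\frac t{4|\mathcal M|}+2\varepsilon\ \ge\ t\max_j\lambda_j\ \ge\ \frac t{|\mathcal M|},$$
so $\lambda_m>0$. Thus every face of the simplex is covered by the closed sets $\{\lambda:W_\lambda\in S_m\}$ indexed by its own vertices. By the Knaster–Kuratowski–Mazurkiewicz lemma [21], these sets have a common point. $\square$

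*Proof of Theorem 1.3.* Let $h>0$, and suppose the pressure is not differentiable at $\beta$. By (F1), $\phi^0_{\beta,h}\ne\phi^1_{\beta,h}$, and the wired measure percolates.

Suppose the free measure percolated too. By uniqueness of infinite clusters and the planar non-coexistence theorem [11, 17], its dual would not percolate. Every box would then be surrounded by open circuits, and a long circuit is joined to the ghost with probability tending to one. Conditioning on the outermost such circuit in a large box would give $\phi^0_{\beta,h}=\phi^1_{\beta,h}$, a contradiction.

For $\beta'<\beta$, (F1) shows that $\phi^1_{\beta',h}$ is dominated by $\phi^0_{\beta,h}$, so it does not percolate. Hence $\beta=\beta_K(h)$. Theorem 1.1 provides such a point for all small $h$, which proves the first two assertions.

Put $u=\beta_K(h)-\beta_c$ and $W=u\mathcal E+h\mathbf 1_{\sigma_0=1}$. As $h\to0$, we may let $\eta\to0$ in Theorem 1.1. Apply (6.1) to the disordered measure with $j=1$, and to the ordered measure with $j=0$. Since $\mu^m[\sigma_0=1]\le a$ for all $m$, we get
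$$u(\Delta+o(1))+h\big(a-\tfrac1q+o(1)\big)\le0\le u(\Delta+o(1))+h\big(a-\tfrac1q+o(1)\big).$$
This gives the slope. $\square$

## 7 Weakly coupled layers

*Proof of Theorem 1.4.* We use squares and tiles in every layer, and $\beta_c$ still denotes the planar critical point. Call a square *primal* if it lies in a primal tile, and *bad* if it lies in a mixed tile.

A primal square that shares a side with a non-primal square is bad. Indeed, it lies in both a primal and a non-primal tile. If these are perpendicular, apply (4.1) once. If they are parallel, apply it twice, through a perpendicular tile.

*Step 1: bad squares are rare.* Let $|\beta-\beta_c|\le s^{-2}$ and $J\le s^{-2}$. On the $d$-dimensional torus of side $6sN$, the law of the bonds within layers has density at most $\exp(Cs^{-2}|\mathbb T|)$ with respect to independent critical planar layers.

Apply (F4) with boxes of the form $\text{tile}\times[0,1]^{d-2}$. The density costs a constant factor per box, and a reflected elementary event occupies a fraction $2^{2-d}$ of the layers. Sort the tiles by tiling and by the parity of their layer. By Lemma 4.1, every limit $\phi$ of torus measures satisfies
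$$\phi[n\text{ given squares are all bad}]\le\kappa^n,\qquad\text{where }\kappa\to0\text{ as }s\to\infty.\tag{7.7}$$

Fix $s$ large. By the Peierls argument, every layer has a unique infinite component of squares of one kind, primal or non-primal. A given square belongs to it with probability at least $0.99$.

*Step 2: the jump.* Let $F$ be the increasing event that a given square is primal. Suppose $\phi^0_\beta=\phi^1_\beta$. This measure is the torus limit and is mixing, so the kind of the infinite component is deterministic. Thus the probability of $F$ is at most $0.01$ or at least $0.99$.

At $\beta=\beta_c\pm s^{-2}$, the layer marginals of both $\phi^0_\beta$ and $\phi^1_\beta$ converge to the unique planar measure as $J\to0$. This follows by sandwiching them between finite-volume measures. By (F3), duality and monotonicity, for large $s$ and small $J$,
$$\phi^1_{\beta_c-s^{-2}}[F]<\tfrac12<\phi^0_{\beta_c+s^{-2}}[F].$$
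Let $\beta_t=\sup\{\beta:\phi^1_\beta[F]<1/2\}$. By (F1), it lies strictly between these two parameters, and
$$\phi^0_{\beta_t}[F]\le0.01,\qquad\phi^1_{\beta_t}[F]\ge0.99.$$
So the pressure is not differentiable at $\beta_t$, and $\phi^1_{\beta_t}$ percolates.

*Step 3: no percolation below $\beta_t$.* By monotonicity, it suffices to treat $\beta\in(\beta_c-s^{-2},\beta_t)$ at which the measure is unique. The infinite component of every layer is then non-primal.

Within a layer, join bad squares at distance at most $10s$, and call the resulting components *islands*. They are finite by (7.7), and finitely many surround any point. *Fill* an island by taking its $5s$-neighbourhood together with all bounded components of the complement.

Every primal square lies in a filled island. Each site of a layer cluster of diameter more than $3s$ is within distance $s$ of a tile with a short crossing, and that tile is primal or mixed. Hence such a cluster lies in a single maximal filled island.

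An infinite cluster at the origin therefore yields, for every $n$, a chain of $n+1$ distinct objects. Each object is a maximal filled island or a layer cluster of diameter at most $3s$. Consecutive objects are joined by distinct open edges between layers.

Given the entry point, there are at most $C^j$ choices for an island of $j$ squares. There are then at most $C(j+1)^2s^2$ choices for the exit edge, where $j=0$ stands for a small cluster. Conditionally on all bonds within layers, $n$ given edges between layers are open with probability at most $(J\beta)^n$. By (7.7), a chain exists with probability at most
$$\Big(CJs^2\sum_{j\ge0}(j+1)^2(C\kappa)^j\Big)^n.$$
For small $J$ this tends to $0$. Thus $\beta_t$ is the critical point, and the spontaneous magnetisation there is positive. $\square$

## 8 Outlook

The conjecture of [18] remains open for non-integer $q$, at a general coexistence point with $h>0$, and in dimension $d\ge3$. Non-integer $q$ would require a substitute for the chessboard estimate in Proposition 4.2. A base point with $h>0$ would require the analogue of (F3) in a field, for which the methods of [13] seem suited.

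In dimension $d\geq3$, the minority colours may percolate in an ordered phase, so the explorations of Section 2.2 would have to be replaced. Our methods also give no information on the isotropic case $J=1$ of Theorem 1.4.
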